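\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[a4paper,margin=25mm]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\sph}{\mathbb{S}^{n-1}}
\newcommand{\eps}{\varepsilon}
\newcommand{\av}{\operatorname{av}}
\newcommand{\Div}{\operatorname{div}}
\newcommand{\bS}{\mathbf{S}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\ex}[1]{\langle #1\rangle}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\Pin}{\Psi^{\mathrm{in}}}

\title{Wave map limits for quantum antiferromagnets\\ and quantum rotors}
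\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We derive the classical nonlinear sigma model, that is, the wave map equation, from the Schr\"odinger dynamics of two lattice systems with broken rotation symmetry. For the nearest-neighbor Heisenberg antiferromagnet of spin $S$ on a torus of side $N$ in dimension $d\ge2$, the N\'eel vector of a well prepared state follows a smooth wave map over macroscopic times, with mean square error $O(1/S+1/N)$. The thermodynamic limit may therefore be taken before the large spin limit. For chains, $\log N\ll S$ is enough. For quantum rotors with a Kac interaction we obtain a similar result at fixed Planck constant. There the wave speed is determined by the elliptic problem that defines the generalized collision invariants of flocking theory. The proofs insert these invariants in a modulated energy, which is controlled by reflection positivity.
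\end{abstract}

\section{Introduction}

An ordered quantum magnet selects a direction, and slow variations of that direction cost little energy. Haldane \cite{Hal} argued that, in a Heisenberg antiferromagnet of large spin, these variations are governed by the nonlinear sigma model. Its classical equation of motion is the wave map equation
\begin{equation}\label{WM}
P_\Omega\big(\partial_t^2\Omega-c^2\Delta\Omega\big)=0,\qquad \Omega:[0,T]\times\T^d\to\sph,\qquad P_\Omega=I_n-\Omega\otimes\Omega,
\end{equation}
with $n=3$. This reduction extends the linear theories \cite{And,HH}. It underlies Haldane's prediction of a gap for chains of integer spin, and the theory of planar antiferromagnets \cite{CHN}. The same equation is expected in the ordered phase of quantum rotors \cite{Sac}.

The rigorous results known to us are of two kinds. Static ones hold uniformly in the volume. They include N\'eel order \cite{DLS,NP,KLS}, the construction of low-lying states that break the symmetry \cite{KT}, upper bounds on the spin wave spectrum \cite{Mom}, and the classical limit of the free energy \cite{Lie}. On the dynamical side, the closest work is that of Fr\"ohlich, Knowles and Lenzmann \cite{FKL}. They obtain classical spin dynamics in the large spin and mean-field limits, over a bounded number of local precession periods. A wave needs about $N$ such periods to cross a sample of side $N$. Over that time the usual semiclassical estimates lose a factor $e^{CN}$, so they require a spin exponentially large in the size of the sample. For the ferromagnet, whose ground states are explicit, low energy wave packets in one dimension are studied in \cite{KNPP}. For classical spins with noise, the harmonic map heat flow is derived in \cite{GKMMN} when the temperature vanishes like a power of $N$.

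In this work we derive \eqref{WM} with errors that are uniform in the size of the sample when $d\ge2$. To our knowledge this was open for both systems. The difficulty is that, in units where the wave has energy of order one, the zero-point fluctuations of the antiferromagnet have energy of order $N^2/S$. This diverges at fixed $S$, and the ground state that carries it is not explicit.

Our starting point is the analysis of a kinetic flocking model by Aceves-S\'anchez, Bostan, Carrillo and Degond \cite{ABCD}. In their problem too, the local equilibria are labelled by an orientation that is not conserved. They show that the generalized collision invariants of Degond and Motsch \cite{DM}, which replace the missing conservation law, form the kernel of the adjoint linearized operator, and they compute them from an elliptic problem by symmetry. Related test functions lead to parabolic flows into the sphere in \cite{DL,LW}. Our systems are Hamiltonian, and the kernel has to be replaced by the generalized kernel. We use its elements to build a modulated energy, in the spirit of \cite{Yau,Bre,Str}, whose time derivative contains no term linear in the fluctuations. The quadratic terms carry a factor $N$. We bound them by combining Gaussian domination with local rotations, which subtracts the ground state energy exactly without computing it.

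Let $d\ge1$, let $N\ge4$ be even, and let $\Lambda=(N^{-1}\mathbb Z/\mathbb Z)^d\subset\T^d$. We write
\[
\av g=N^{-d}\sum_{x\in\Lambda}g_x,\qquad x^i=x+e_i/N,\qquad D_ig_x=N(g_{x^i}-g_x),\qquad \Delta_N=-\sum_iD_i^*D_i .
\]
The eigenvalues of $-\Delta_N$ are $N^2\lambda_k$, where $\lambda_k=4\sum_i\sin^2(\pi k_i/N)$ and $k\in(\mathbb Z/N\mathbb Z)^d$. The number
\[
G_N=N^{-d}\sum_{k\ne0}\lambda_k^{-1/2}
\]
is of order $\log N$ if $d=1$, and of order one if $d\ge2$. We denote by $\ex{O}$ the \emph{real part} of the expectation of $O$ in the normalized state under consideration. Let $e$ be the last vector of the canonical basis of $\R^n$. A map $\Omega_0:\T^d\to\sph$ is called \emph{liftable} if $\Omega_0=Re$ for some smooth $R:\T^d\to SO(n)$. Smooth maps homotopic to a constant are liftable, and so are all smooth maps if $d=1$ or $n=2$.

\medskip\noindent\textbf{The antiferromagnet.} Each site carries spin operators $\bS_x$ of spin $S\in\{\frac12,1,\dots\}$. The Hamiltonian and the evolution in macroscopic time are
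\[
H_A=\sum_{x,i}\bS_x\cdot\bS_{x^i},\qquad \Psi(t)=\exp(-\mathrm itNH_A/S)\Pin .
\]
Let $\eta_x=\pm1$ be the parity of the site, and $\sigma_x=\eta_x\bS_x/S$ the N\'eel field. Put $\cD(z)=\frac12\av|Dz|^2$. Then $\cD(\sigma)$ equals $N^{2-d}S^{-2}H_A$ plus a constant. We call $e_0$ its lowest eigenvalue.

\begin{theorem}\label{ThA}
Let $\Omega$ be a smooth solution of \eqref{WM} with $n=3$ and $c^2=4d$. Define
\[
p=\frac{\Omega\times\partial_t\Omega}{4d},\qquad s_x(t)=\frac{\Omega+\eta_xp/N}{|\Omega+\eta_xp/N|}(t,x),
\]
\[
X(t)=\ex{\cD(\sigma-s)}-e_0,\qquad Y(t)=\av\ex{|\sigma-s|^2},\qquad \delta_A=\frac{G_N}{S}+\frac1{\sqrt{SN^{d-1}}} .
\]
There is a constant $C$, independent of $N$ and $S$, with the following properties.
\begin{enumerate}
\item For every initial state and every $t\in[0,T]$, we have $X(t)\ge\frac12\av|D(\ex{\sigma}-s)|^2$ and
\[
X(t)+Y(t)\le C\big(X(0)+Y(0)+N^{-2}\big).
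\]
\item Assume that $\Omega(0)$ is liftable and $\delta_A\le1$. Let $\Pin$ be a ground state of
\begin{equation}\label{field}
H_A+SN^{-2}\sum_x\eta_x\,(\Delta_Ns-2s)_x(0)\cdot\bS_x .
\end{equation}
Then $X(0)+Y(0)\le C\delta_A$, and consequently
\[
\sup_{0\le t\le T}\av\ex{|\sigma_x-\Omega(t,x)|^2}\le C(\delta_A+N^{-2}).
\]
\end{enumerate}
\end{theorem}

In \eqref{field} the magnet is prepared in an external field of relative size $1/N$, which is switched off at time zero. The last bound is $O(1/S+1/N)$ if $d\ge2$. If $d=1$, it tends to zero when $N\to\infty$ and $\log N\ll S$.

\medskip\noindent\textbf{The rotors.} Now $n\ge2$, the state is a function of $(\sigma_x)\in(\sph)^\Lambda$, and $\nabla_x,\Delta_x$ act on the variable $\sigma_x$. The interaction has a range of $\ell\in[1,N]$ lattice spacings. With $\eps=\ell/N$ and the Kac kernel $J=(1-\eps^2\Delta_N)^{-1}$, we set
\[
H_R=-\frac{\hbar^2}2\sum_x\Delta_x+\frac14\sum_{x,y}J_{xy}|\sigma_x-\sigma_y|^2,\qquad \mathrm i\hbar\eps\,\partial_t\Psi=H_R\Psi .
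\]
The constant $\hbar>0$ is fixed. Here we put $\cD(z)=\frac1{2\eps^2}\av z\cdot(1-J)z$, and $e_0$ is the lowest eigenvalue of $\eps^{-2}N^{-d}H_R$.

For $\xi\in\R^n$, let $\varphi_\xi>0$ be the normalized ground state of $-\frac{\hbar^2}2\Delta_v-\xi\cdot v$ on $\sph$, and $E(|\xi|)$ its energy. We assume that
\begin{equation}\label{hyp}
\cV(\rho)=\tfrac12\rho^2+E(\rho)\ \text{ has a unique minimizer $r$ in $[0,\infty)$, with $r>0$ and $\cV''(r)>0$.}
\end{equation}
By Lemma \ref{generic}, this holds for all $\hbar<2/\sqrt{n(n-1)}$ outside a countable set. The equilibrium densities are $M_\Omega=\varphi_{r\Omega}^2$. For $W\perp\Omega$, let $\partial_WM_\Omega$ be the derivative with respect to $\Omega$ in the direction $W$. We define $\psi_W$ and the constant $I>0$ by
\begin{equation}\label{cell}
-\Div_v(M_\Omega\nabla_v\psi_W)=\partial_WM_\Omega,\qquad\int\psi_WM_\Omega\dd v=0,\qquad I|W|^2=\int|\nabla_v\psi_W|^2M_\Omega\dd v .
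\end{equation}

\begin{theorem}\label{ThR}
Assume \eqref{hyp} and $\delta_R:=(G_N/\ell)^{1/2}+\ell/N\le1$. Let $\Omega$ be a smooth solution of \eqref{WM} with $c^2=r^2/I$, and let $\psi=\psi_{\partial_t\Omega}$. Define
\[
X(t)=\tfrac12\av\big\|\big(-\mathrm i\hbar\eps^{-1}\nabla_x-\nabla_v\psi(t,x,\sigma_x)\big)\Psi\big\|^2+\ex{\cD(\sigma-r\Omega)}-e_0,
\]
and $Y(t)=\av\ex{|J(\sigma-r\Omega)|^2}$. Let $q_x^\Omega$ be the projection, in the variable $\sigma_x$, onto the orthogonal complement of $\varphi_{r\Omega(t,x)}$.
\begin{enumerate}
\item For every smooth initial state and every $t\in[0,T]$, we have $X(t)\ge0$ and
\[
X(t)+Y(t)+\av\|q_x^\Omega\Psi(t)\|^2\le C\big(X(0)+Y(0)+\delta_R\big).
\]
The constant $C$ depends on an upper bound for $X(0)$, but not on $N$ or $\ell$.
\item If $\Omega(0)$ is liftable, the state \eqref{rotorin} satisfies $X(0)+Y(0)\le C\delta_R$.
\end{enumerate}
\end{theorem}

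Thus, for $d\ge2$, one may let $N\to\infty$ first and $S$ or $\ell$ afterwards. We do not identify an exact limit equation at fixed $S$ or $\ell$, and we do not go beyond the first singularity of $\Omega$.

Section \ref{Prel} gathers the static tools. The generalized invariants are determined in Section \ref{Inv}. Section \ref{Fluc} contains the estimates on the fluctuations, and Section \ref{Init} the construction of the initial states. In Section \ref{Macro} we prove the two theorems and comment on the limit.

\section{Preliminaries}\label{Prel}

Constants may depend on $d,n,\hbar,T,\Omega$ and the lift $R$, but never on $N,S,\ell$. To treat both models together, we put $J=1$, $r=1$ and $\cK=0$ for the antiferromagnet, and $\cK=-\frac{\hbar^2}{2\eps^2}\av\Delta_x$ for the rotors. In both cases
\[
\cD(z)=-\tfrac12\av z\cdot J\Delta_Nz,\qquad \cH:=\cK+\cD(\sigma)\ge e_0,
\]
and the excess energy $h=\ex{\cH}-e_0$ is conserved. The matrix $J$ is symmetric, stochastic and translation invariant, with eigenvalues $\hat J_k\in(0,1]$. We write $m=J\sigma$ and $\bar\sigma=\av\sigma$. Since we take real parts, $\ex{\sigma_x^a\sigma_y^b}$ does not depend on the order of the factors. Expressions of degree at most two in $\sigma$ can therefore be handled under $\ex{\cdot}$ as if the variables commuted.

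The ground state $\Psi_0$ of $\cH$ is unique. For the antiferromagnet it has total spin zero, by the Lieb--Mattis theorem \cite{LM}, and it can be chosen real in the eigenbasis of the operators $\bS_x^3$. For the rotors it is smooth and positive, hence invariant under $O(n)$ and under the symmetries of $\Lambda$. Expectations in $\Psi_0$ are written $\ex{\cdot}_0$.

For any $R:\Lambda\to SO(n)$ there is a unitary operator $\cU_R$, commuting with $\cK$, such that $\cU_R^*\sigma_x\cU_R=R_x\sigma_x$. If $b:\Lambda\to\R^n$, $z=\sigma-b$ and $\zeta=Jz$, then
\begin{equation}\label{twist}
\cD(Rz)-\cD(z)\le\tfrac12\av\big(|D(R\zeta)|^2-|D\zeta|^2\big)=N^2\sum_i\av\,\zeta_{x^i}\cdot(I_n-R_{x^i}^TR_x)\zeta_x .
\end{equation}
For the antiferromagnet this is an identity. For the rotors, we have
\[
2\cD(z)=\min_y\av\big(\eps^{-2}|z-y|^2+|Dy|^2\big),
\]
with minimizer $y=\zeta$, and it suffices to try $y=R\zeta$ in the formula for $\cD(Rz)$.

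The next statement is the Gaussian domination of \cite{FSS,DLS,FILS}. We include the ground state argument of \cite{KLS}, because all components must be shifted at once.

\begin{lemma}\label{GD}
For all $b:\Lambda\to\R^n$ and $R:\Lambda\to SO(n)$, we have $\cK+\cD(R\sigma-b)\ge e_0$.
\end{lemma}

\begin{proof}
After conjugating by $\cU_R$, we may take $R=I_n$. Up to a positive factor, $\cD(z)=\sum j_{xy}|z_x-z_y|^2$, where $j$ is the adjacency matrix or the Kac kernel. Let $\theta$ be a reflection in a pair of hyperplanes bisecting bonds, and $\Lambda_\pm$ the two halves of $\Lambda$.

The matrix $(j_{x,\theta y})_{x,y\in\Lambda_+}$ is positive semidefinite. For the adjacency matrix it is diagonal. For the Kac kernel it equals $\frac12(J_{\rm even}-J_{\rm odd})$, where $J_{\rm even}$ and $J_{\rm odd}$ are the restrictions of $J$ to even and odd functions, viewed as matrices on $\Lambda_+$. The odd restriction of $-\Delta_N$ exceeds the even one by a nonnegative diagonal matrix, so $J_{\rm odd}\le J_{\rm even}$.

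There is an antiunitary map $\Theta$ from the Hilbert space of $\Lambda_+$ to that of $\Lambda_-$ which carries $\sigma_x$ to $\sigma_{\theta x}$ and preserves the kinetic energy. For rotors it is the reflection followed by complex conjugation. For spins it is the reflection followed by the time reversal $\bS\mapsto-\bS$; note that $\eta_{\theta x}=-\eta_x$. Hence
\[
\cK+\cD(\sigma-b)=K^+\otimes1+1\otimes\Theta K^-\Theta^{-1}-\sum_lC_l^+\otimes\Theta C_l^-\Theta^{-1}.
\]
Here $K^+$ and $C_l^+$ are self-adjoint and depend only on $b|_{\Lambda_+}$, the $C_l^+$ are bounded, and $K^-,C_l^-$ are the same operators built from $b\circ\theta$.

Write a state in Schmidt form $\sum\gamma_\alpha f_\alpha^+\otimes\Theta f_\alpha^-$, with $\gamma_\alpha\ge0$. The expectation of the $l$-th product is
\[
\sum_{\alpha,\beta}\gamma_\alpha\gamma_\beta(f^+_\alpha,C_l^+f^+_\beta)\overline{(f^-_\alpha,C_l^-f^-_\beta)}\le\frac12\sum_\pm\sum_{\alpha,\beta}\gamma_\alpha\gamma_\beta|(f^\pm_\alpha,C_l^\pm f^\pm_\beta)|^2 .
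\]
Let $e_0(b)$ be the lowest eigenvalue of $\cK+\cD(\sigma-b)$, and $b^\pm$ the even extensions of $b|_{\Lambda_\pm}$. The trial states $\sum\gamma_\alpha f_\alpha^\pm\otimes\Theta f_\alpha^\pm$ give $2e_0(b)\ge e_0(b^+)+e_0(b^-)$.

The function $e_0(b)$ is continuous, invariant under addition of constants, and coercive modulo constants. Among its minimizers, choose one with the fewest bonds on which $Db\ne0$. If there were such a bond, we could reflect through it. Both $b^\pm$ would be minimizers, and one of them would have fewer such bonds. So a constant is a minimizer.
\end{proof}

The usual infrared bound follows.

\begin{lemma}\label{IR}
The quantity $\av\ex{|m-\bar\sigma|^2}_0$ is at most $CG_N/S$ for the antiferromagnet, and at most $CG_N/\ell$ for the rotors.
\end{lemma}

\begin{proof}
Let $g$ be a real eigenfunction of $-\Delta_N$ with eigenvalue $N^2\lambda_k\ne0$ and $\av g^2=1$. Put
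\[
O=\av(g\,\sigma\cdot e),\qquad\mu=N^2\lambda_k\hat J_k,\qquad B=\ex{O(\cH-e_0)O}_0=\tfrac12\ex{[O,[\cH,O]]}_0 .
\]
Lemma \ref{GD} with $b=\alpha ge$ reads $\cH-e_0-\alpha\mu O+\alpha^2\mu/2\ge0$. Test it on $(1+\beta O)\Psi_0$ and use $\ex{O}_0=0$. The terms of second order in $(\alpha,\beta)$ give
\[
\beta^2B-2\alpha\beta\mu\ex{O^2}_0+\alpha^2\mu/2\ge0,\qquad\text{hence}\qquad\ex{O^2}_0\le(B/2\mu)^{1/2}.
\]
For the rotors, $B\le\hbar^2/(2\eps^2N^{2d})$. For the antiferromagnet, the only part of $\cH$ that does not commute with the $\bS_x^3$ is
\begin{equation}\label{off}
\cH'=\tfrac12N^{2-d}S^{-2}\sum_{x,i}\big(\bS_x^+\bS_{x^i}^-+\bS_x^-\bS_{x^i}^+\big).
\end{equation}
Each of its terms has norm at most $CN^{2-d}$ and shifts $O$ by $\pm(g_x+g_{x^i})/(SN^d)$. Thus $B\le CN^{2-2d}S^{-2}$.

It follows that $\hat J_k^2\ex{O^2}_0$ is at most $CN^{-d}\lambda_k^{-1/2}$ divided by $\ell$ or by $S$. By symmetry the same holds for the other components of $\sigma$. Parseval's identity completes the proof.
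\end{proof}

The last two lemmas of this section concern the rotors. The map $\xi\mapsto\varphi_\xi$ is analytic, and the spectral gap above $\varphi_\xi$ is bounded below for $|\xi|\le1$. First order perturbation theory turns $\cV'(r)=0$ into
\begin{equation}\label{self}
\int vM_\Omega\dd v=r\Omega .
\end{equation}
In particular $r<1$.

\begin{lemma}\label{generic}
Let $\hbar_c=2/\sqrt{n(n-1)}$. Hypothesis \eqref{hyp} holds for all $\hbar\in(0,\hbar_c)$, with at most countably many exceptions.
\end{lemma}

\begin{proof}
Second order perturbation theory gives $\cV''(0)=1-\hbar_c^2/\hbar^2<0$, so the minimizers are positive. Let $E_1$ be the function $E$ for $\hbar=1$. Then $\cV(\hbar^2y)=\hbar^2(\hbar^2y^2/2+E_1(y))$. The minimum of the bracket is a concave function of $\hbar^2$, and the minimizer is unique wherever this function is differentiable. A positive minimizer solves $\hbar^2=-E_1'(y)/y$, and it is degenerate only at a critical point of the right-hand side. That function is analytic, positive and tends to zero at infinity, so it has countably many critical values.
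\end{proof}

The field $\tilde m_x=m_x-J_{00}\sigma_x$ does not depend on $\sigma_x$, and
\begin{equation}\label{J00}
(J^2)_{00}\le J_{00}=N^{-d}\sum_k(1+\ell^2\lambda_k)^{-1}\le N^{-d}+G_N/(2\ell)\le C\delta_R^2 .
\end{equation}
With the other variables frozen, let $q_x$ be the projection in $L^2(\mathrm d\sigma_x)$ onto the orthogonal complement of $\varphi_{\tilde m_x}$. Counting excitations by such projections is familiar from \cite{Pic}.

\begin{lemma}\label{MF}
For every state of the rotors, $\av\|q_x\Psi\|^2+\av\ex{(|m_x|-r)^2}\le C(1+h)\delta_R^2$.
\end{lemma}

\begin{proof}
Since $J^2\le J$, we have $-\frac12\av\sigma\cdot m\ge\av(\frac12|m|^2-\sigma\cdot m)$. Replacing $m$ by $\tilde m$ and using the gap, we get, for some $c_0>0$,
\[
N^{-d}H_R\ge\tfrac12+\av\big(\cV(|\tilde m_x|)+c_0q_x\big)-2J_{00}.
\]
By \eqref{self}, the product of the states $\varphi_{re}$ has energy per site at most $\frac12+\cV(r)$. Hence $N^{-d}\ex{H_R}\le\frac12+\cV(r)+\eps^2h$. By \eqref{hyp}, $(\rho-r)^2\le C(\cV(\rho)-\cV(r))$ on $[0,1]$. We conclude with \eqref{J00}.
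\end{proof}

\section{Characterization of the generalized invariants}\label{Inv}

Following \cite{ABCD}, we linearize the fast, spatially homogeneous dynamics at an equilibrium, and examine the adjoint $\cL^\star$ of the linearized operator. In both models the angular momentum lies in $\ker\cL^\star$. The observables that measure the orientation are those which $\cL^\star$ maps to the angular momentum. We call them generalized invariants.

For the antiferromagnet, the commutation relations give the exact equation
\begin{equation}\label{Heis}
\frac{\mathrm d}{\mathrm dt}\ex{\sigma_x}=\frac{\eta_x}N\ex{\sigma_x\times\Delta_N\sigma_x}.
\end{equation}
Notice that $\Delta_N(\eta g)=-\eta(4dN^2g+\Delta_Ng)$. On classical configurations $\Omega+\eta\pi$ with $\Omega$ and $\pi$ independent of $x$, the flow is therefore $N$ times the vector field $(\Omega,\pi)\mapsto(-4d\,\Omega\times\pi,0)$. Its linearization at $(\Omega,0)$ has square zero. The components of $\pi$ span $\ker\cL^\star$, and the transverse components of the N\'eel vector are the generalized invariants. The two corresponding balances are
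\begin{equation}\label{bal}
\partial_t\Omega=-4d\,\Omega\times p,\qquad\partial_tp=\Omega\times\Delta\Omega .
\end{equation}
They hold for the pair $(\Omega,p)$ of Theorem \ref{ThA}, and they make $s$ an approximate solution of the classical lattice equation.

\begin{proposition}\label{approx}
Define $\nu=-s\cdot\Delta_Ns$ and $\omega=\eta(\Delta_Ns+\nu s)/N$. Then, uniformly in $t$ and $x$,
\[
|\nu|+|\partial_t\nu|+|D\omega|\le C,\qquad|\partial_ts-s\times\omega|\le CN^{-2}.
\]
\end{proposition}

\begin{proof}
We have $s=\rho(\Omega+\eta p/N)$, where $\rho=(1+|p|^2/N^2)^{-1/2}$ equals $1+O(N^{-2})$ in every $C^k$ norm. Thus $Ds$ and $D\partial_ts$ are bounded. Since $\nu_x=\frac12N^2\sum_{y\sim x}|s_y-s_x|^2$, so are $\nu$ and $\partial_t\nu$. Next,
\[
\Delta_Ns=\Delta\Omega-4dN\eta\rho\,p+O(N^{-1}).
\]
Hence $\omega=-4dp+O(N^{-1})$, which bounds $D\omega$. Finally,
\[
s\times\omega=\frac\eta N\,s\times\Delta_Ns=-4d\,\Omega\times p+\frac\eta N\,\Omega\times\Delta\Omega+O(N^{-2}).
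\]
By \eqref{bal}, this is $\partial_ts+O(N^{-2})$.
\end{proof}

For the rotors the homogeneous dynamics is the Hartree equation
\[
\mathrm i\hbar\partial_t\varphi=-\tfrac{\hbar^2}2\Delta_v\varphi-(\xi\cdot v)\varphi,\qquad\xi=\int v|\varphi|^2\dd v .
\]
Writing $\varphi=\sqrt\rho\,e^{\mathrm i\vartheta/\hbar}$, we have $\partial_t\rho+\Div_v(\rho\nabla_v\vartheta)=0$, and $\int\rho\,Av\cdot\nabla_v\vartheta\dd v$ is conserved for every skew matrix $A$. For $W\perp\Omega$ put
\[
A_W=W\otimes\Omega-\Omega\otimes W,\qquad\text{so that}\quad A_W\Omega=W.
\]
Let $(\rho_1,\vartheta_1)$ be a perturbation of the equilibrium $\rho=M_\Omega$, $\nabla_v\vartheta=0$. The linear form $a_W=\int M_\Omega A_Wv\cdot\nabla_v\vartheta_1\dd v$ lies in $\ker\cL^\star$. A function $F(v)$ defines the form $\int F\rho_1\dd v$, whose image is $\cL^\star F=\int M_\Omega\nabla_vF\cdot\nabla_v\vartheta_1\dd v$.

\begin{proposition}\label{GCI}
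For a smooth function $F$ on $\sph$, the following statements are equivalent:
\begin{enumerate}
\item $\cL^\star F=a_W$;
\item $\Div_v\big(M_\Omega(A_Wv-\nabla_vF)\big)=0$;
\item $F-\psi_W$ is constant.
\end{enumerate}
Moreover, $\psi_W$ is smooth in $(\Omega,W,v)$, and there is $I>0$, independent of $\Omega$, such that
\begin{equation}\label{mom}
\int\nabla_v\psi_W\cdot\nabla_v\psi_{W'}\,M_\Omega\dd v=I\,W\cdot W',\qquad\int\nabla_v\psi_W\,M_\Omega\dd v=rW .
\end{equation}
\end{proposition}

\begin{proof}
The right-hand side of the equation in \eqref{cell} has zero integral. The Lax--Milgram lemma and elliptic regularity give a unique smooth solution. The first two statements are equivalent by integration by parts. Differentiating $M_{e^{\alpha A_W}\Omega}(v)=M_\Omega(e^{-\alpha A_W}v)$ at $\alpha=0$ yields
\begin{equation}\label{rot}
\partial_WM_\Omega=-A_Wv\cdot\nabla_vM_\Omega=-\Div_v(M_\Omega A_Wv),
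\end{equation}
so the last two are equivalent as well.

By uniqueness, $\psi_W(v)$ is linear in $W$ and invariant when an element of $O(n)$ acts on $\Omega,W,v$ together. This gives the joint smoothness and the first formula in \eqref{mom}. For the second, multiply the equation by $v$ and use \eqref{self}. It shows in particular that $I>0$.
\end{proof}

If $M_\Omega$ were a von Mises distribution, $\partial_WM_\Omega$ would be a multiple of $(v\cdot W)M_\Omega$, and \eqref{cell} would be the equation for the collision invariants in \cite{DM,ABCD}.

For a function $F(v)$, we define a number $[F]$ and a vector $F^\sharp\perp\Omega$ by
\[
[F]=\int FM_\Omega\dd v,\qquad F^\sharp\cdot W=\int F\,\partial_WM_\Omega\dd v\quad(W\perp\Omega).
\]
Thus $[\psi_W]=0$ and $\psi_W^\sharp=IW$. The words even and odd will refer to the map $\iota=2\Omega\otimes\Omega-I_n$. The functions $\psi_W$ and $\partial_WM_\Omega$ are odd, and $\iota A_W\iota=-A_W$. Hence $\nabla_v\psi_W\cdot\nabla_v\psi_{W'}$ and $A_{W'}v\cdot\nabla_v\psi_W$ are even. Every even function has $F^\sharp=0$.

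\begin{lemma}\label{dtchi}
Let $\Omega(t)$ and $\tau(t)\perp\Omega(t)$ be smooth, and let $\chi(t)=\psi_{\tau(t)}$. Then
\[
[\partial_t\chi]=-I\,\tau\cdot\partial_t\Omega,\qquad(\partial_t\chi)^\sharp=I\,P_\Omega\partial_t\tau .
\]
\end{lemma}

\begin{proof}
The first formula follows by differentiating $\int\chi M_\Omega\dd v=0$. Put $A=A_{\partial_t\Omega}$, and let $W(t)\perp\Omega(t)$ solve $\partial_tW=AW$. Then $\partial_tW$ is parallel to $\Omega$. The pair $(\Omega,W)$ rotates with angular velocity $A$, so
\[
\partial_t(\partial_WM_\Omega)=-Av\cdot\nabla_v\partial_WM_\Omega .
\]
This function is even, while $\chi$ is odd. Differentiating $\int\chi\,\partial_WM_\Omega\dd v=I\tau\cdot W$ therefore gives $(\partial_t\chi)^\sharp\cdot W=I\partial_t\tau\cdot W$.
\end{proof}

\section{Control of the fluctuations}\label{Fluc}

The following estimate is the reason for the uniformity in $N$. Its left-hand side is the spin current carried by the fluctuations. The Cauchy--Schwarz inequality would bound it in terms of their full energy, zero-point motion included. In fact the energy above $e_0$ suffices.

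\begin{proposition}\label{current}
In either model, let $b:\Lambda\to\R^n$, $z=\sigma-b$ and $\zeta=Jz$. For every state and every field $A$ of skew matrices on $\Lambda$,
\[
\big|\av\ex{A\zeta\cdot\Delta_N\zeta}\big|\le C\|DA\|_\infty\Big(\ex{\cK+\cD(z)}-e_0+\av\ex{|\zeta|^2}\Big).
\]
\end{proposition}

\begin{proof}
Since $A$ is skew, $\ex{A_x\zeta_x\cdot\zeta_x}=0$. Hence $\av\ex{A\zeta\cdot\Delta_N\zeta}=-Q$, where
\[
Q=N\sum_i\av\ex{\zeta_{x^i}\cdot(D_iA)_x\zeta_x}.
\]
By linearity, we may assume that all $A_x$ are multiples of a single matrix and that $\|D_iA\|_\infty\le1$. Take $R=\exp(\mp A)$. Then $R_{x^i}^TR_x=\exp(\pm D_iA/N)$, which differs from $I_n\pm D_iA/N$ by at most $1/(2N^2)$ in norm. Lemma \ref{GD} gives $\cK+\cD(Rz)\ge e_0$. Together with \eqref{twist}, this implies
\[
\ex{\cK+\cD(z)}-e_0\ge\ex{\cD(z)-\cD(Rz)}\ge\pm Q-\tfrac d2\av\ex{|\zeta|^2}.\qedhere
\]
\end{proof}

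In the rest of this section we work at a fixed time in the setting of Theorem \ref{ThR}. We write $\delta=\delta_R$ and
\[
\zeta=J(\sigma-r\Omega)=m-r\Omega+O(\eps^2).
\]
Smooth functions of $(x,v)$ are evaluated at $(x,\sigma_x)$ under $\av\ex{\cdot}$, and constants may depend on their $C^k$ norms. For real bounded fields $B_x(\sigma)$, define the current and the relative current by
\[
\cJ(B)=\frac\hbar\eps\av\int B_x\cdot\operatorname{Im}(\overline\Psi\nabla_x\Psi)\dd\sigma,\qquad\tilde\cJ(B)=\cJ(B)-\av\ex{\nabla_v\psi\cdot B}.
\]
Put $\tilde\Psi=\exp\big(-\mathrm i\eps\hbar^{-1}\sum_x\psi(t,x,\sigma_x)\big)\Psi$. Then $\tilde\cJ$ is the current of $\tilde\Psi$, and $X$ is the expectation of $\cK+\cD(\sigma-r\Omega)-e_0$ in $\tilde\Psi$. Applying Lemma \ref{GD} and Proposition \ref{current} to $\tilde\Psi$, we get $X\ge0$ and
\begin{equation}\label{curR}
\big|\av\ex{A\zeta\cdot\Delta_N\zeta}\big|\le C\|DA\|_\infty(X+Y).
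\end{equation}
Where $\Psi\ne0$, we have $|\nabla_x\tilde\Psi|^2=\big|\nabla_x|\Psi|\big|^2+|\operatorname{Im}(\overline{\tilde\Psi}\nabla_x\tilde\Psi)|^2/|\Psi|^2$. Lemma \ref{GD}, applied to $|\Psi|$, shows that the last term alone contributes at most $X$ to the energy. Therefore
\begin{equation}\label{dia}
|\tilde\cJ(B)|^2\le2X\av\ex{|B_x|^2}.
\end{equation}
Expanding the squares in $X$, we also find
\begin{equation}\label{Xexp}
X=h-\cJ(\nabla_v\psi)+\tfrac12\av\ex{|\nabla_v\psi|^2}+r\av\ex{\zeta}\cdot\Delta\Omega-\frac{r^2}2\int_{\T^d}|\nabla\Omega|^2\dd x+O(\eps).
\end{equation}
By \eqref{dia} and \eqref{Xexp} at time zero, $h\le C(1+X(0))$. We may thus use $h\le C$ from now on.

\begin{lemma}[Local equilibrium]\label{LE}
Let $F(x,v)$ be smooth, and let $g_x(\sigma)$ be uniformly bounded and independent of $\sigma_x$. Then
\begin{gather}
\av\|q^\Omega_x\Psi\|^2+\av\ex{|\Omega\cdot\zeta|}\le C(Y+\delta),\label{LE1}\\
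\av\ex{g_xF}=\av\Big\langle g_x\int F(x,v)\varphi^2_{m_x}\dd v\Big\rangle+O(\delta),\label{LE2}\\
\av\ex{F}=\int_{\T^d}[F]\dd x+\frac1r\av F^\sharp\cdot\ex{\zeta}+O(Y+\delta).\label{LE3}
\end{gather}
\end{lemma}

\begin{proof}
With the other variables frozen, $q_x^\Omega-q_x$ has norm at most $C|\tilde m_x-r\Omega|$. Moreover,
\[
2r\,\Omega\cdot(m-r\Omega)=|m|^2-r^2-|m-r\Omega|^2 .
\]
So \eqref{LE1} follows from Lemma \ref{MF} and \eqref{J00}. By the same two results, replacing $\Psi$ by $(1-q_x)\Psi$ and $m_x$ by $\tilde m_x$ changes each side of \eqref{LE2} by $O(\delta)$. After this replacement the two expectations agree.

To get \eqref{LE3}, take $g=1$ and expand $\xi\mapsto\int F\varphi_\xi^2\dd v$ at $r\Omega$, with a quadratic remainder. The tangential part of its gradient is $F^\sharp/r$, and the normal part is handled by \eqref{LE1}. Replacing Riemann sums by integrals costs $O(1/N)\le O(\delta)$.
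\end{proof}

Proposition \ref{GCI} says that $A_Wv$ and $\nabla_v\psi_W$ differ by a field that preserves $M_\Omega$. The next result shows that such fields carry almost no current in the many-body system, despite the factor $\eps^{-1}$ in $\cJ$.

\begin{proposition}\label{divfree}
Let $V(x,v)$ be a smooth tangent field on $\sph$ with $\Div_v(M_\Omega V)=0$. Then
\[
|\tilde\cJ(V)|\le C\sqrt{X(Y+\delta)}+C\eps .
\]
\end{proposition}

\begin{proof}
We compare $V$ with a field that preserves the exact ground state density. Fix $x$, and write
\[
H_R=-\tfrac{\hbar^2}2\Delta_x+H^{(x)}-\sigma_x\cdot\tilde m_x,
\]
where $H^{(x)}$ does not involve $\sigma_x$. The last term is bounded by one. By the Feynman--Kac formula, $e^{-H_R}\Psi_0$ and $e^{\hbar^2\Delta_x/2}e^{-H^{(x)}}\Psi_0$ are pointwise comparable, with a universal constant. The first function is a multiple of $\Psi_0$, and the heat kernel of the sphere at a fixed time is bounded above and below. Hence the conditional wave function
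\[
a_x=\Psi_0\Big(\int\Psi_0^2\dd\sigma_x\Big)^{-1/2}\qquad\text{satisfies}\qquad C^{-1}\le a_x\le C .
\]
In particular, the measures $a_x^2\dd\sigma_x$ obey a uniform Poincar\'e inequality.

Put $f=\Psi/\Psi_0$, $f_x=\int fa_x^2\dd\sigma_x$ and $\Psi_x=f_x\Psi_0$. As a function of $\sigma_x$, $\Psi_x$ is a multiple of $a_x$. Integration by parts gives
\begin{equation}\label{GSR}
h=\frac{\hbar^2}{2\eps^2}\av\int|\nabla_xf|^2\Psi_0^2\dd\sigma,
\end{equation}
and the Poincar\'e inequality yields
\begin{equation}\label{Poi}
\av\|\Psi-\Psi_x\|^2=\av\int|f-f_x|^2\Psi_0^2\dd\sigma\le C\eps^2 .
\end{equation}

Let $V_x^0=VM_\Omega/a_x^2$. This field is bounded, and $\Psi_0^2V_x^0$ is divergence free in $\sigma_x$. We may therefore subtract $f_x$ in the current:
\[
\cJ(V^0)=\frac\hbar\eps\av\operatorname{Im}\int\overline{(f-f_x)}\,V_x^0\cdot\nabla_xf\,\Psi_0^2\dd\sigma=O(\eps).
\]
Since $\int\nabla_v\psi\cdot V^0_x\,a_x^2\dd\sigma_x=0$, the estimate \eqref{Poi} also gives $\av\ex{\nabla_v\psi\cdot V^0}=O(\eps)$. Thus $\tilde\cJ(V^0)=O(\eps)$.

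Next, $|V-V^0_x|\le C|a_x-\varphi_{r\Omega}|$. Both functions on the right are positive unit vectors of $L^2(\mathrm d\sigma_x)$, so that $\|a_x-\varphi_{r\Omega}\|^2\le2\|q_x^\Omega a_x\|^2$ in that space. Using the bound on $a_x$, then \eqref{Poi} and \eqref{LE1}, we obtain
\[
\av\ex{|V-V^0_x|^2}\le C\av\big(\|\Psi-\Psi_x\|^2+\|q_x^\Omega\Psi_x\|^2\big)\le C(Y+\delta).
\]
It remains to apply \eqref{dia} to $V-V^0$.
\end{proof}

Let $W(x)\perp\Omega$ be smooth and $V=A_Wv-\nabla_v\psi_W$. The function $\nabla_v\psi\cdot V$ is even, and $[\nabla_v\psi\cdot V]=0$ by Proposition \ref{GCI}. Combining \eqref{LE3} with Proposition \ref{divfree}, we arrive at
\begin{equation}\label{key}
\big|\cJ(A_Wv)-\cJ(\nabla_v\psi_W)\big|\le C\sqrt{X(Y+\delta)}+C(Y+\delta).
\end{equation}
This is the many-body form of the relation $\cL^\star\psi_W=a_W$.

\section{Construction of the initial states}\label{Init}

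We first break the symmetry of $\Psi_0$ at a small cost in energy. The idea of multiplying $\Psi_0$ by a function of the order parameter is that of \cite{KT}; we need a quantitative version. In this section $\delta\le1$ stands for $\delta_A$ or $\delta_R$.

\begin{lemma}\label{broken}
In either model there is a state $\Phi$ such that, with $\zeta'=J(\sigma-re)$,
\[
\ex{\cH}_\Phi-e_0+\av\ex{|\zeta'|^2}_\Phi\le C\delta,
\]
and the matrices $\ex{\zeta'_x\otimes\zeta'_{x^i}}_\Phi$ are symmetric.
\end{lemma}

\begin{proof}
\emph{The antiferromagnet.} Let $\Phi$ be proportional to $g\Psi_0$, where $g=\exp(\kappa\bar\sigma^3/2)$ and $\kappa=\delta^{-1}\log(6/\delta)$. Each term of \eqref{off} shifts $\bar\sigma^3$ by $\pm2/(SN^d)$. Hence
\[
\tfrac12[g,[\cH,g]]=-2\sinh^2\Big(\frac\kappa{2SN^d}\Big)\,g\cH'g .
\]
We have $\|\cH'\|\le CN^2$ and $\kappa/(SN^{d-1})\le\delta\log(6/\delta)$. It follows that $\ex{\cH}_\Phi-e_0\le C\delta^2\log^2(6/\delta)\le C\delta$.

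Let $L=\sum_{\eta_x=1}\bS_x$ be the spin of the even sublattice. Write $|L|^2=j(j+1)$, where $j\le j_*=SN^d/2$. Since $\Psi_0$ has total spin zero, $\bar\sigma\Psi_0=L\Psi_0/j_*$. So $\bar\sigma^3$ and $L^3/j_*$ have the same law in $\Psi_0$, and Lemma \ref{IR} gives
\[
\ex{j(j+1)}_0=j_*^2\ex{|\bar\sigma|^2}_0\ge(1-C\delta)j_*^2 .
\]
As $1/j_*\le C\delta$, we deduce that $\ex{1-j/j_*}_0\le C\delta$. Thus $j\ge(1-C\delta)j_*$ with probability at least $1/2$. By rotation invariance, the law of $L^3$ given $j$ is uniform on $\{-j,\dots,j\}$. Hence $L^3\ge j-\delta j_*$ with conditional probability at least $\delta/3$, and $\bar\sigma^3\ge1-C\delta$ with probability at least $\delta/6$. By convexity of the logarithmic moment generating function,
\[
\ex{\bar\sigma^3}_\Phi\ge\kappa^{-1}\log\ex{\exp(\kappa\bar\sigma^3)}_0\ge1-C\delta .
\]
Therefore $\av\ex{|\zeta'|^2}_\Phi=2+1/S-2\ex{\bar\sigma^3}_\Phi\le C\delta$.

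The state $\Phi$ is invariant under rotations about $e$, so the entries $(a,3)$ and $(3,a)$ of $\ex{\zeta'_x\otimes\zeta'_{x^i}}_\Phi$ vanish for $a=1,2$. The entries $(1,2)$ and $(2,1)$ vanish because $\Phi$ is real, while $\bS^1_x\bS^2_y$ is imaginary and self-adjoint for $x\ne y$.

\emph{The rotors.} Let $\kappa=\sqrt\ell$ and $\Phi=\sqrt{g(\bar\sigma)}\,\Psi_0$, where $g(\xi)$ is $\exp(\kappa e\cdot\xi)$ divided by its mean over the sphere of radius $|\xi|$. Then $\Phi$ is smooth and normalized, and rotation invariant functions of $\sigma$ have the same law in $\Phi$ and $\Psi_0$. Since $|\nabla\log g|\le2\kappa$, formula \eqref{GSR} gives
\[
\ex{\cH}_\Phi-e_0\le C\kappa^2/(\eps N^d)^2\le C/\ell .
\]
Given $|\bar\sigma|$, the direction $u$ of $\bar\sigma$ has density proportional to $\exp(-\kappa|\bar\sigma||u-e|^2/2)$. Hence $\ex{|\bar\sigma-|\bar\sigma|e|^2}_\Phi\le C/\kappa$. Now
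\[
|m_x-re|\le2|m_x-\bar\sigma|+\big||m_x|-r\big|+\big|\bar\sigma-|\bar\sigma|e\big|,
\]
and Lemmas \ref{IR} and \ref{MF} give $\av\ex{|\zeta'|^2}_\Phi\le C\delta$. The matrices are symmetric because $\Phi$ is invariant under the lattice reflection that exchanges $x$ and $x^i$.
\end{proof}

\begin{proposition}\label{prep}
If $R:\Lambda\to SO(n)$ satisfies $\|DR\|_\infty\le C$, then in the state $\cU_R\Phi$ we have
\[
\ex{\cK+\cD(\sigma-rRe)}-e_0\le C\delta .
\]
\end{proposition}

\begin{proof}
Let $z'=\sigma-re$. The left-hand side is $\ex{\cK+\cD(Rz')}_\Phi-e_0$, and $\cD(z')=\cD(\sigma)$. Apply \eqref{twist}. By Lemma \ref{broken}, only the symmetric part of $N^2(I_n-R_{x^i}^TR_x)$ contributes to the expectation. It equals $\frac12(D_iR)^TD_iR$, which is bounded. The left-hand side is therefore at most $\ex{\cH}_\Phi-e_0+C\av\ex{|\zeta'|^2}_\Phi$.
\end{proof}

\section{Macroscopic equations}\label{Macro}

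\subsection{Proof of Theorem \ref{ThA}}

Put $z=\sigma-s$. Since $\ex{\cD(z)}=\ex{\cD(\sigma-\ex{\sigma})}+\cD(\ex{z})$, Lemma \ref{GD} gives
\begin{equation}\label{Xpos}
X\ge\tfrac12\av|D\ex{z}|^2 .
\end{equation}
We have $|\sigma_x|^2=1+1/S$ and $s_x\cdot\sigma_x\le1$. Hence
\begin{equation}\label{Yid}
Y=1/S-2\av s\cdot\ex{z},\qquad\av|s\cdot\ex{z}|\le Y/2 .
\end{equation}
With the notation of Proposition \ref{approx}, let $\varrho=\partial_ts-s\times\omega$ and
\[
\cE=X+\av(\nu\,s\cdot\ex{z}),\qquad\text{so that}\quad|\cE-X|\le C_1Y.
\]
The excess energy $h$ is constant, and $X=h+\av\ex{\sigma}\cdot\Delta_Ns+\cD(s)$. Using $\Delta_Ns+\nu s=N\eta\omega$, $s\cdot\partial_ts=0$ and \eqref{Heis}, we obtain
\[
\frac{\mathrm d\cE}{\mathrm dt}=\av\Big(\omega\cdot\ex{\sigma\times\Delta_N\sigma}+\ex{z}\cdot(\Delta_N+\nu)\partial_ts+\partial_t\nu\;s\cdot\ex{z}\Big).
\]
Insert $\sigma=s+z$ in the first term. The part without $z$ vanishes, because $\Delta_Ns$ is a combination of $\omega$ and $s$. The two linear parts are
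\[
\omega\cdot(z\times\Delta_Ns)=-\nu\,z\cdot(s\times\omega),\qquad\av\,\omega\cdot(s\times\Delta_Nz)=-\av\,z\cdot\Delta_N(s\times\omega).
\]
Therefore
\[
\frac{\mathrm d\cE}{\mathrm dt}=\av\Big(\ex{(\omega\times z)\cdot\Delta_Nz}-D\ex{z}\cdot D\varrho+\nu\,\ex{z}\cdot\varrho+\partial_t\nu\;s\cdot\ex{z}\Big).
\]
In the same way, \eqref{Yid} and \eqref{Heis} give
\[
\frac{\mathrm dY}{\mathrm dt}=-2\av\Big(\ex{z}\cdot\varrho+\Big\langle\Big(\frac{\eta s}N\times z\Big)\cdot\Delta_Nz\Big\rangle\Big).
\]
The fields $D\omega$ and $D(\eta s/N)$ are bounded. By Proposition \ref{current}, both quadratic terms are at most $C(X+Y)$ in absolute value. Since $|\varrho|+|D\varrho|\le C/N$, the other terms are at most $C(X+Y+N^{-2})$, by \eqref{Xpos} and \eqref{Yid}.

The quantity $Z=\cE+(C_1+1)Y+N^{-2}$ is comparable to $X+Y+N^{-2}$, and $Z'\le CZ$. The first statement follows from Gronwall's lemma.

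For the second statement, observe that $X(0)+Y(0)$ is, up to an additive constant, $N^{2-d}S^{-2}$ times the expectation of \eqref{field}. So it is enough to find one state with $X(0)+Y(0)\le C\delta_A$. Compose the lift of $\Omega(0)$, at each site, with a rotation of angle $O(1/N)$ that sends $\Omega(0,x)$ to $s_x(0)$. This gives $R:\Lambda\to SO(3)$ with $Re=s(0)$ and $\|DR\|_\infty\le C$. In the state $\cU_R\Phi$, we have $X(0)\le C\delta_A$ by Proposition \ref{prep}, and $Y(0)=\av\ex{|\zeta'|^2}_\Phi\le C\delta_A$ by Lemma \ref{broken}. Finally, $|s-\Omega|\le C/N$. \qed

\subsection{Proof of Theorem \ref{ThR}}

For smooth functions $F(t,x,v)$ and smooth skew fields $A(t,x)$, the Schr\"odinger equation gives the exact balances
\begin{align}
\frac{\mathrm d}{\mathrm dt}\av\ex{F}&=\av\ex{\partial_tF}+\cJ(\nabla_vF),\label{cont}\\
\frac{\mathrm d}{\mathrm dt}\cJ(Av)&=\cJ(\partial_tA\,v)+\av\ex{Am\cdot\Delta_Nm}.\label{ang}
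\end{align}
Indeed, rotations commute with $\Delta_x$, and the torque is $\eps^{-2}A\sigma\cdot(J-1)\sigma=A\sigma\cdot\Delta_Nm$. There $\sigma=m-\eps^2\Delta_Nm$ may be replaced by $m$, since $A$ is skew.

Write $\delta=\delta_R$, and put
\[
A=A_{\partial_t\Omega},\qquad\tau=P_\Omega\partial_t^2\Omega,\qquad\chi=\psi_\tau .
\]
Then $\partial_tA=A_\tau$, and the wave map equation reads
\begin{equation}\label{WM2}
r^2\Delta\Omega=I\tau-r^2|\nabla\Omega|^2\Omega .
\end{equation}
The modulated energy is built from the angular momentum and the generalized invariant:
\[
\cE=h-\cJ(Av)+\av\ex{\chi}+\frac12\int_{\T^d}\big(I|\partial_t\Omega|^2-r^2|\nabla\Omega|^2\big)\dd x .
\]

\medskip\noindent\emph{Step 1: comparison with $X$.} By Lemma \ref{LE}, \eqref{mom} and \eqref{WM2}, we have, up to errors $O(Y+\delta)$,
\[
\av\ex{|\nabla_v\psi|^2}=I\int_{\T^d}|\partial_t\Omega|^2\dd x,\qquad\av\ex{\chi}=\frac Ir\av\,\tau\cdot\ex{\zeta}=r\av\ex{\zeta}\cdot\Delta\Omega .
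\]
Insert these relations in \eqref{Xexp}, and use \eqref{key} with $W=\partial_t\Omega$. We obtain
\begin{equation}\label{comp}
|\cE-X|\le\tfrac12X+C_1(Y+\delta).
\end{equation}

\medskip\noindent\emph{Step 2: evolution of $\cE$.} Let
\[
\alpha=I\int_{\T^d}\tau\cdot\partial_t\Omega\dd x,\qquad\beta=\frac Ir\av\ex{\zeta}\cdot P_\Omega\partial_t\tau .
\]
From \eqref{cont}, \eqref{ang} and \eqref{WM2},
\begin{equation}\label{dE}
\frac{\mathrm d\cE}{\mathrm dt}=\big(\cJ(\nabla_v\psi_\tau)-\cJ(A_\tau v)\big)+\av\ex{\partial_t\chi}-\av\ex{Am\cdot\Delta_Nm}+2\alpha .
\end{equation}
The first bracket is $O(X+Y+\delta)$, by \eqref{key} with $W=\tau$. Lemma \ref{dtchi} and \eqref{LE3} give
\[
\av\ex{\partial_t\chi}=-\alpha+\beta+O(Y+\delta).
\]
In the torque term, write $m=rJ\Omega+\zeta$. The function $J\Omega-\Omega=\eps^2J\Delta_N\Omega$ and its discrete derivatives are $O(\eps^2)$. Summing by parts, and using $A\Omega=\partial_t\Omega$ and \eqref{curR}, we get
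\[
\av\ex{Am\cdot\Delta_Nm}=\alpha+r\av\ex{\zeta}\cdot(\partial_t-A)\Delta\Omega+O(X+Y+\eps).
\]
Now $(\partial_t-A)\Omega=0$, and $A\tau$ is parallel to $\Omega$. So \eqref{WM2} implies $r^2P_\Omega(\partial_t-A)\Delta\Omega=IP_\Omega\partial_t\tau$. The normal component is handled by \eqref{LE1}, and therefore
\[
\av\ex{Am\cdot\Delta_Nm}=\alpha+\beta+O(X+Y+\delta).
\]
Both $\alpha$ and $\beta$ cancel in \eqref{dE}. Hence $|\cE'|\le C(X+Y+\delta)$.

\medskip\noindent\emph{Step 3: evolution of $Y$.} The continuity equation for $|\Psi|^2$ gives
\[
\frac12\frac{\mathrm dY}{\mathrm dt}=\tilde\cJ(J\zeta)+\av\ex{(J\zeta)_x\cdot(\nabla_v\psi-r\partial_t\Omega)} .
\]
By \eqref{dia}, the first term is at most $\sqrt{2XY}$. By \eqref{J00}, $(J\zeta)_x$ is within $C\delta^2$ of a bounded function independent of $\sigma_x$. We can thus use \eqref{LE2} to replace $\nabla_v\psi$ by $\int\nabla_v\psi\,\varphi_{m_x}^2\dd v$, with an error $O(\delta)$. By \eqref{mom}, this integral is $r\partial_t\Omega+O(|m_x-r\Omega|)$. Hence $|Y'|\le C(X+Y+\delta)$.

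By \eqref{comp}, the quantity $Z=\cE+(C_1+1)(Y+\delta)$ is comparable to $X+Y+\delta$, and $Z'\le CZ$. Gronwall's lemma and \eqref{LE1} prove the first statement.

\medskip\noindent\emph{Step 4: the initial state.} Let $R$ be a smooth lift of $\Omega(0)$, and set
\begin{equation}\label{rotorin}
\Pin=\exp\Big(\frac{\mathrm i\eps}\hbar\sum_x\psi(0,x,\sigma_x)\Big)\,\cU_R\Phi .
\end{equation}
Then $\tilde\Psi=\cU_R\Phi$ at time zero, so $X(0)\le C\delta$ by Proposition \ref{prep}. With $z'=\sigma-re$, we have $Y(0)=\av\ex{|J(Rz')|^2}_\Phi$. Using the Frobenius norm and scalar product,
\[
|J(Rz')_x-R_x\zeta'_x|^2\le4\sum_yJ_{xy}|R_y-R_x|^2=-8\eps^2R_x:(J\Delta_NR)_x\le C\eps^2 .
\]
Lemma \ref{broken} now gives $Y(0)\le C\delta$. \qed

\subsection{Properties of the limit}

In lattice units, the speed in Theorem \ref{ThA} is $2S\sqrt d$, the value given by spin wave theory \cite{And}. For $d\ge2$ and $N\ge S$, the error $1/S$ is optimal, since $\ex{|\sigma_x-u|^2}\ge1/S$ for every state and every unit vector $u$. For $d=1$, the condition $\log N\ll S$ should be compared with the correlation length of order $e^{\pi S}$ predicted in \cite{Hal}. Beyond that length no classical description is expected.

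The theorem also identifies the magnetization, although it is $N$ times smaller than the N\'eel field. Indeed, $D_i\sigma_x=-\eta_xN(\bS_x+\bS_{x^i})/S$ and $D_is=\partial_i\Omega-2\eta p+O(1/N)$. For the initial states \eqref{field}, inequality \eqref{Xpos} thus gives
\[
\av\Big|\frac NS\ex{\bS_x+\bS_{x^i}}-\frac{\Omega\times\partial_t\Omega}{2d}+\eta_x\partial_i\Omega\Big|^2\le C(\delta_A+N^{-2}).
\]

The lifting assumption enters only through the initial states. For any smooth data, the product of the coherent states with $\ex{\sigma_x}=s_x(0)$ has $Y(0)=1/S$ and $X(0)\le dN^2/S$. So the first statement of Theorem \ref{ThA} gives convergence in every homotopy class when $S\gg N^2$.

For the rotors, let $|W|=1$. By Proposition \ref{GCI}, $\nabla_v\psi_W$ is the orthogonal projection of $A_Wv$ onto the gradients in $L^2(M_\Omega)$, and its mean is $rW$. Since $A_Wv$ is not a gradient and $\nabla_v\psi_W$ is not constant,
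\[
r^2<I<\int|A_Wv|^2M_\Omega\dd v .
\]
Thus $c$ is strictly less than the classical value $1$, and treating $M_\Omega$ as a rigid body would also give a wrong speed. The constant $I$ is a moment of inertia in the sense of Thouless and Valatin \cite{TV}. For $n=2$, equation \eqref{cell} can be integrated in the angular variable $\phi$. One finds $\partial_\phi\psi_W=1-2\pi M_\Omega^{-1}\big/\int_0^{2\pi}M_\Omega^{-1}\dd\phi$, and
\[
c^2=\frac{r^2}{I},\qquad I=1-4\pi^2\Big(\int_0^{2\pi}\frac{\mathrm d\phi}{M_\Omega}\Big)^{-1}.
\]
The deficit $1-I$ is the expression that Leggett \cite{Leg} obtained in his study of nonclassical rotational inertia.

At fixed $S$ or $\ell$ and $d\ge2$, one expects \eqref{WM} to hold exactly as $N\to\infty$, with $c^2$ equal to the ratio of the true spin stiffness to the true susceptibility \cite{HH}. Our estimates bound the deviation from the leading order equation, but they do not prove this.

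\end{document}
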